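\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{tanlem}{Tangency Lemma}
\newtheorem*{genlem}{Genus Lemma}
\newtheorem*{isolem}{Isolation Lemma}
\newtheorem*{rellem}{Relation Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\Aff{\mathbb A}
\newcommand\Ex{\mathbb E}
\newcommand\GG{\mathcal G}
\newcommand\RR{\mathcal R}
\newcommand\hh{\hat h}
\newcommand\hp{h_\phi}
\newcommand\hmin{h_{\min}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

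\title[Logarithmic bounds for preperiodic points]{Logarithmic bounds for preperiodic points of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a rational function of degree $d\geq2$ that is not a Latt\`es map. If $\phi$ is defined over a number field and has $s$ places of bad reduction, we show that either it has at most $C\log 2s$ rational preperiodic points or its height is less than $(2s)^C$. If $\phi$ is defined over a function field of characteristic zero and gonality $\gamma$, and is not isotrivial, we show that it has at most $C\log2\gamma$ rational preperiodic points. The constant $C$ depends only on $d$, and both bounds have the optimal order of growth. We deduce the Morton--Silverman conjecture for the projective line over function fields of characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

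Our main arithmetic result is the following bound.

\begin{theorem}\label{thm:nf}
For every $d\geq2$ there is a constant $C=C(d)$ with the following property. Let $K$ be a number field and let $S$ be a set of $s$ places of $K$ that includes the archimedean places. Let $\phi\in K(z)$ have degree $d$ and potentially good reduction outside $S$. If $\phi$ is not a Latt\`es map and $\hmin(\phi)\geq(2s)^C$, then
\[
|\PrePer(\phi,K)|\leq C\log 2s .
\]
\end{theorem}

The field enters only through the number $s$, which is at least $[K:\QQ]/2$.

Here $\PrePer(\phi,K)$ is the set of points of $\PP^1(K)$ with finite forward orbit. The \emph{minimal height} $\hmin(\phi)$ is the infimum of the logarithmic Weil heights of the coefficient vectors of the $\bar K$-conjugates of $\phi$. It is comparable to an ample height on the moduli space $\mathrm M_d$. A \emph{Latt\`es map} is a finite quotient of a self-map of an elliptic curve. The problem behind all bounds of this kind is due to Morton and Silverman \cite{MS}; we state it for the projective line.

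\begin{conj}[Uniform Boundedness Conjecture]\label{conj}
For $\phi\in K(z)$ of degree $d\geq2$, the number $|\PrePer(\phi,K)|$ is bounded in terms of $d$ and $[K:\QQ]$.
\end{conj}

For a given $s$, the height condition in Theorem~\ref{thm:nf} excludes only finitely many conjugacy classes.

\begin{corollary}\label{cor:finite}
Fix $d$ and $s$. Among all non-Latt\`es maps of degree $d$ over all number fields with at most $s$ bad or archimedean places, those with more than $C(d)\log2s$ rational preperiodic points fall into finitely many $\bar\QQ$-conjugacy classes.
\end{corollary}

\begin{example}\label{ex:sharp}
The logarithm cannot be improved. Let $\phi(z)=z^2+a$, where $a$ is an arbitrarily large integer, and let $K$ be generated by a point of period $n$. We may take $s\leq[K:\QQ]\leq2^n$, and there are at least $n$ rational periodic points. Some condition on the height is also necessary: over the $n$-th cyclotomic field, $z^2$ has at least $n$ preperiodic points and $s\leq n$. We explain in Section~\ref{sec:lattes} why Latt\`es maps have to be excluded.
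\end{example}

Over function fields, both the set $S$ and the height condition disappear. By a \emph{function field} we mean the function field of a curve over an algebraically closed field $k$ of characteristic zero. Its \emph{gonality} is the least value of $[K:k(t)]$ for $t\in K\setminus k$, and it plays the role of $[K:\QQ]$. A map is \emph{isotrivial} if it is $\bar K$-conjugate to a map defined over $k$. We write $\hh$ for the canonical height of $\phi$.

\begin{theorem}\label{thm:ff}
For every $d\geq2$ there is a constant $C=C(d)$ with the following property. Let $K$ be a function field of gonality $\gamma$, and let $\phi\in K(z)$ be a map of degree $d$ that is neither isotrivial nor Latt\`es. Then
\[
|\PrePer(\phi,K)|\leq C\log2\gamma ,
\]
and every other point $x\in\PP^1(K)$ satisfies $\hh(x)\geq(2\gamma)^{-C}\hmin(\phi)$.
\end{theorem}

Example~\ref{ex:sharp}, with $a$ transcendental, shows that this logarithm is optimal too. The last assertion is the dynamical Lang conjecture over function fields, with polynomial dependence on the gonality. Since Latt\`es maps can be handled with modular curves, we obtain the function field case of Conjecture~\ref{conj}.

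\begin{corollary}\label{cor:ubc}
The number of rational preperiodic points of a non-isotrivial map of degree $d\geq2$ over a function field is bounded in terms of $d$ and the gonality.
\end{corollary}

\begin{corollary}\label{cor:dyn}
Consider any non-isotrivial, non-Latt\`es family of maps of degree $d$ over a complex curve. Every irreducible curve of preperiodic points with orbits of size $n$ has gonality at least $\frac12e^{n/C(d)}$.
\end{corollary}

Canci and Vishkautsan \cite{CV} used unit equations to bound the number of rational periodic points linearly in $d$ and exponentially in $s$. Their approach was carried over to preperiodic points in \cite{Tr,CTV}. For fixed $d$, the best bounds in terms of $s$ have order $s\log s$. They are due to Benedetto \cite{Be} for polynomials and to Yap \cite{Yap} for rational functions. Bounds independent of $s$ are known for special families, notably for $z^d+a$ with $d\geq4$ over a fixed number field, by Zhang \cite{Zh}.

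Over function fields, Doyle and Poonen \cite{DP} proved uniform boundedness for $z^d+a$, and Looper \cite{Lo} proved it for polynomials over a fixed field. Ji and Xie \cite{JX} recently showed that the gonality of dynatomic curves tends to infinity in every non-isotrivial one-parameter family. This gives Corollary~\ref{cor:ubc} within each such family, with a bound that depends on the family. Our bounds are uniform over the whole moduli space, and they determine the rate of growth. For the analogous question on abelian varieties, see \cite{LY}.

Theorem~\ref{thm:nf} does not prove Conjecture~\ref{conj} over number fields, and it gives nothing new when $\hmin(\phi)<(2s)^C$. We also do not track the dependence on $d$, which was the concern of \cite{CV}.

The proofs begin with a statement in which no dynamics occurs. For maps $x,y$ from a curve to $\PP^1$, let $\delta_v(x,y)$ be the intersection multiplicity of their graphs above the point $v$.

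\begin{tanlem}
For every $\eps>0$ there is a constant $C_\eps$, depending only on $\eps$, with the following property. Let $X$ be a compact Riemann surface of genus $g$. Let $u,y_1,\dots,y_n\colon X\to\PP^1$ be distinct holomorphic maps of degree at most $\Delta$, where $n\geq3$ and $\Delta\geq1$. Let $E$ be a finite set outside which the $y_i$ take pairwise distinct values, and let $R$ be the set of points outside $E$ at which $u$ agrees with some $y_i$. Then
\[
\sum_{v\in X}\max_i\delta_v(u,y_i)\leq(1+\eps)|R|+C_\eps(g+|E|+\Delta).
\]
\end{tanlem}

This is a version of the theorem of Yamanoi \cite{Ya1} and McQuillan on moving targets; see \cite{Ga} for both proofs. We need the constant to be independent of $n$, so we give a direct proof by the Schwarz lemma. The use of holomorphic motions in such problems goes back to Yamanoi \cite{Ya2}.

Whenever a preperiodic point $x$ meets a critical point $\omega$, the graphs of $\phi(x)$ and $\phi(\omega)$ are tangent. Ingram's theorem on critical heights \cite{In} produces many such meetings, and the Tangency Lemma limits their number. The outcome is the Genus Lemma of Section~\ref{sec:genus}: the number of rational preperiodic points is at most linear in the ratio of the genus to the height of $\phi$. That bifurcations force the genus to grow is also the principle behind \cite{JX}, where it is implemented differently.

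The passage from a linear bound to a logarithmic one uses \emph{multilinear relations}, that is, polynomial relations of degree at most one in each variable. There are $2^M$ multilinear monomials in $M$ points, so relations appear once $M$ is logarithmically large. The Isolation Lemma of Section~\ref{sec:iso} shows that if any $M$ preperiodic points satisfy a relation, then the relations among $O(M)$ of them leave no room to deform $\phi$. Over a function field, the relations come from counting dimensions. Over a number field they come from the Relation Lemma of Section~\ref{sec:rel}, which combines Runge's method with an auxiliary polynomial of the kind used by Roth. The arithmetic B\'ezout theorem then bounds the height of $\phi$.

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

\section{Properties of heights and chordal valuations}\label{sec:prelim}

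Let $K$ be a number field or a function field. For a number field, sums over places carry the usual weights $[K_v:\QQ_v]/[K:\QQ]$, which we omit from the notation. For a function field we take $|\cdot|_v=e^{-\ord_v}$ with weight $1$. The Weil height $h(x)$ is then the degree of $x$ as a map to $\PP^1$, and replacing $K$ by a finite extension multiplies all heights by its degree. Heights and sums over places extend to $\bar K$ in the usual way. Put $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$ otherwise. Put $\iota=1$ for number fields and $\iota=0$ for function fields.

We call $\phi$ \emph{normalized} if $\phi(\infty)=1$ and $\phi(1)=\phi(0)=0$. Thus
\[
\phi(z)=z(z-1)p(z)/q(z),
\]
with $p,q$ monic of degrees $d-2$ and $d$. The vector $b$ of the other coefficients of $p$ and $q$ ranges over an open set $\mathcal B\subset\Aff^{2d-2}$. Every map has a fixed point with nonzero multiplier, by the index formula. Choosing another preimage of this point, and a preimage of that, we can normalize any map over an extension of degree at most $C$. Each conjugacy class has finitely many normalized members.

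For normalized $\phi$ we put $\hp=h(1:b)+\iota$. Over a function field, $\phi$ is non-isotrivial exactly when $b$ is nonconstant. We assume this in the present section, so that $\hp\geq1$. We have $\hmin(\phi)\leq\hp\leq C(\hmin(\phi)+\iota)$, because the heights of the three normalizing points are linearly bounded by the height of the map. We also have the standard estimate $|\hh-h|\leq C\hp$. The Latt\`es maps form a Zariski closed subset of $\mathrm M_d$ (see \cite{Mi}), and hence of $\mathcal B$.

\begin{lemma}[Ingram]\label{lem:crit}
If $\phi$ is normalized and not Latt\`es, then some critical point $\omega$ satisfies $\hh(\omega)\geq c\hp-C\iota$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{In}, the sum of the canonical heights of the critical points is comparable to an ample height on $\mathrm M_d(\bar\QQ)$ away from the Latt\`es maps. This is the number field case.

In both settings, $\hh(\omega)=d^{-n}h(\phi^n(\omega))+O(d^{-n}\hp)$. So for a fixed large $n$ we may replace $\hh(\omega)$ by $d^{-n}h(\phi^n(\omega))$. Given a map over a function field, adjoin the critical points. Specialize the constants to $\bar\QQ$, preserving the degrees of $b$ and of the $\phi^n(\omega)$, and keeping the curve out of the Latt\`es locus. Now apply the number field inequality at points of the curve whose heights tend to infinity.
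\end{proof}

The \emph{chordal valuation} on $\PP^1(\CC_v)$ is
\[
\delta_v(x,y)=-\log\frac{|x\wedge y|_v}{\|x\|_v\|y\|_v}\geq0,
\]
with the Euclidean norm at archimedean places and the maximum norm elsewhere. For $x\neq y$ we have $\sum_v\delta_v(x,y)=h(x)+h(y)+O(\iota)$. Let $F$ be a homogeneous lift of $\phi$ and put
\[
\lambda_v=C\bigl(\log(\|F\|_v^{2d}/|\Res F|_v)+C\iota_v\bigr),
\]
with $C$ large. Then $\lambda_v\geq\iota_v$ and $\sum_v\lambda_v\leq C\hp$. We call $v$ \emph{regular} if $\lambda_v=0$. A function field has at most $C\hp$ irregular places. The usual resultant estimate gives
\begin{equation}\label{eq:lip}
\delta_v(\phi(x),\phi(y))\geq\delta_v(x,y)-\lambda_v .
\end{equation}
If $\omega$ is critical, the form $F(x)\wedge F(\omega)$ is divisible by $(x\wedge\omega)^2$, and so
\begin{equation}\label{eq:double}
\delta_v(\phi(x),\phi(\omega))\geq2\delta_v(x,\omega)-C\lambda_v .
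\end{equation}

We use the following facts about the Arakelov--Green function $\GG_v$ of $\phi$; see \cite[Chapters 8 and 10]{BR} and \cite{FRL}. It has the form
\[
\GG_v(x,y)=\delta_v(x,y)+\psi_v(x)+\psi_v(y),
\]
where
\[
\psi_v(x)=\lim_{n\to\infty}\frac{\log\|F^n(x)\|_v}{d^n}-\log\|x\|_v-\frac{\log|\Res F|_v}{2d(d-1)},\qquad|\psi_v|\leq\lambda_v .
\]
It does not depend on the coordinate, and it equals the chordal valuation in any coordinate in which $\phi$ has good reduction. It is positive semidefinite on signed measures with continuous potentials on the Berkovich line. Finally,
\begin{equation}\label{eq:sum}
\sum_v\GG_v(x,y)=\hh(x)+\hh(y)\qquad(x\neq y).
\end{equation}

For $\Lambda\geq1$ we split $\GG_v=\GG_v^\Lambda+e_v^\Lambda$, where
\[
e_v^\Lambda(x,y)=\max\{0,\delta_v(x,y)-\Lambda\lambda_v\}
\]
and $\GG_v^\Lambda$ is obtained from $\GG_v$ by replacing $\delta_v$ with $\min\{\delta_v,\Lambda\lambda_v\}$.

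Fix $C_0=C_0(d)\geq1$ such that $\hh(x)\leq C_0\hp$ whenever $x$ is critical or $h(x)=0$. We call a finite set $X\subset\PP^1(\bar K)$ \emph{small} if $\sum_{x\in X}\hh(x)\leq2dC_0\hp$. The next lemma is a form, uniform in $\phi$, of estimates of Baker \cite{Ba} and of Favre and Rivera-Letelier \cite{FRL}.

\begin{lemma}\label{lem:energy}
Let $X$ be a small set of $N$ points, let $z\in\PP^1(\bar K)$, and put $\mathcal E=(N\Lambda+N^2e^{-c\Lambda})\hp+\iota N^2$. Then
\[
\sum_v\sum_{\substack{x,y\in X\\x\neq y}}e_v^\Lambda(x,y)\leq C\mathcal E,
\qquad
\sum_v\sum_{x\in X}\GG_v^\Lambda(x,z)\leq C\sqrt{\mathcal E\Lambda\hp}.
\]
\end{lemma}

\begin{proof}
Up to an additive constant, $\psi_v=\sum_{n\geq0}d^{-n-1}\sigma\circ\phi^n$, where $\sigma(x)=\log\|F(x)\|_v-d\log\|x\|_v$. The oscillation of $\sigma$ is at most $\lambda_v$. If $\delta_v(x,y)>\lambda_v$, then $|\sigma(x)-\sigma(y)|\leq\iota_ve^{\lambda_v-\delta_v(x,y)}$. Splitting the series at $n=\Lambda/2$ and using \eqref{eq:lip}, we get
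\[
|\psi_v(x)-\psi_v(y)|\leq Ce^{-c\Lambda}\lambda_v\quad\text{whenever}\quad\delta_v(x,y)\geq\Lambda\lambda_v .
\]

Attach to $x$ a probability measure on the boundary of the disc $\delta_v(x,\cdot)\geq\Lambda\lambda_v$. We take normalized arc length if $v$ is archimedean, and the mass at the corresponding Berkovich point otherwise (the Gauss point if $\lambda_v=0$). Let $k_v(x,y)$ be the integral of $\GG_v$ against the measures attached to $x$ and $y$. This kernel is positive semidefinite, and
\[
k_v(x,y)=\GG_v^\Lambda(x,y)+O(e^{-c\Lambda}\lambda_v+\iota_v).
\]
In particular $\sum_vk_v(x,x)\leq C\Lambda\hp$ for every $x$. By \eqref{eq:sum},
\[
\sum_v\sum_{x,y\in X}k_v(x,y)+\sum_v\sum_{x\neq y}e_v^\Lambda(x,y)\leq C\mathcal E .
\]
Both terms on the left are nonnegative, which gives the first inequality. The second follows from the Cauchy--Schwarz inequality for $\sum_vk_v$.
\end{proof}

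Now let $K$ be a function field. Taking $\Lambda=C\log2N$, we obtain for small sets $X$
\begin{equation}\label{eq:coll}
\sum_{v\text{ regular}}\ \sum_{x\neq y\in X}\delta_v(x,y)\leq CN(\log2N)\hp .
\end{equation}
If $K$ has genus $g$, we put
\[
\chi(K)=(2g-2)/\hp\geq-2 ,
\]
with $\hp$ computed over $K$.

A \emph{chain} is a set of distinct points $x,\phi(x),\dots,\phi^n(x)$, and $\phi^n(x)$ is its \emph{top}. A \emph{configuration} is either a chain or a finite set $P$ that is \emph{invariant}, meaning $\phi(P)\subset P$. A configuration is \emph{low} if it is invariant, or if it is a chain whose top has canonical height at most $C_0\hp$. Low configurations are small, and their points have height at most $C\hp$.

\begin{lemma}\label{lem:disc}
Let $P\subset\PP^1(\bar K)$ be a low configuration. If $P$ is a chain, assume that its top is $K$-rational. Then
\[
\chi(K(P))\leq\chi(K)+C\log[K(P):K].
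\]
The same holds for the set of critical points.
\end{lemma}

\begin{proof}
Adjoin the points one at a time, going down from the top in the case of a chain. It is then enough to treat one point $x$, of degree $D\geq2$, whose conjugates form a small set. A place of $K(x)$ with ramification index $r$ above $v$ gives $r$ conjugates whose mutual valuations $\delta_v$ are at least $1/r$. These pairs contribute at least $r-1$. By \eqref{eq:coll}, the total ramification above regular places is at most $CD(\log2D)\hp$. Above the irregular places it is at most $CD\hp$. The Riemann--Hurwitz formula completes the proof.
\end{proof}

\section{Proof of the Tangency Lemma}

\begin{proof}[Proof of the Tangency Lemma]
Apply the M\"obius transformation over $\CC(X)$ that takes $y_1,y_2,y_3$ to $0,1,\infty$. This leaves $R$ unchanged, and changes the degrees and the left-hand side by $O(\Delta)$. We may also assume $|E|\geq3$. Put $m_v=\max_i\delta_v(u,y_i)$.

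Give $X^\circ=X\setminus E$ and $X'=X^\circ\setminus R$ their hyperbolic metrics $\rho^\circ$ and $\rho'$, of curvature $-1$. Their areas are $2\pi a$ and $2\pi(a+|R|)$, where $a=2g-2+|E|$. Let $dA$ be the area form of $\rho'$. For $p\in X^\circ$ put
\[
\Omega_p=\PP^1\setminus\{y_1(p),\dots,y_n(p)\}.
\]
For $p\in X'$, let $U(p)$ be the logarithm of the ratio, at the point $u(p)$, of the hyperbolic metric of $\Omega_p$ to the spherical metric. If $\xi$ is a local coordinate at $v\in E\cup R$, then
\begin{equation}\label{eq:Uasy}
U=m_v\log(1/|\xi|)+O(\log\log(1/|\xi|)).
\end{equation}
For the upper bound, compare $\Omega_p$ with the largest disc about $u(p)$ that it contains. For the lower bound, compare it with the sphere punctured at the nearest $y_i(p)$ and at the two points of $\{0,1,\infty\}$ farthest from $y_i(p)$.

\smallskip\noindent\textbf{Step 1: an integral formula.}
Fix $r=1/10$ and put $\kappa=-\log(1-r^2)$. Let $\nu$ be the smooth measure on $X$ given by the Laplacian of $\log(1+|u|^2)$ away from the poles of $u$. Its mass is $4\pi\deg u$. For $p\in X'$, choose a universal covering $\varpi\colon\DD\to X'$ with $\varpi(0)=p$. Choose a function $V$ on $\DD$ such that $V-U\circ\varpi$ is smooth with Laplacian $-\varpi^*\nu$. The number
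\[
J(p)=\frac1{2\pi}\int_0^{2\pi}V(re^{i\theta})\,d\theta-V(0)
\]
does not depend on these choices. We claim that
\begin{equation}\label{eq:Jint}
\int_{X'}J\,dA=2\pi\kappa\Bigl(\sum_vm_v-2\deg u\Bigr).
\end{equation}

Write $U=U_0+U_1$, where $U_0$ is smooth on $X'$ and equals $m_v\log(1/|\xi|)$ near each puncture. By \eqref{eq:Uasy}, $U_1$ is integrable against $dA$. Averaging over hyperbolic circles of a fixed radius preserves integrals, so $U_1$ contributes nothing to \eqref{eq:Jint}. The Laplacian of $U_0$ has total mass $2\pi\sum m_v$ on $X'$. Jensen's formula and Fubini's theorem now give \eqref{eq:Jint}, because
\[
\frac1{2\pi}\int_{|z|<r}\log\frac r{|z|}\,\frac{4\,dx\,dy}{(1-|z|^2)^2}=\kappa .
\]

\smallskip\noindent\textbf{Step 2: pointwise bounds.}
Take a universal covering $\DD\to X^\circ$ sending $0$ to $p$, and lift $\varpi$ to a map $\tau\colon\DD\to\DD$ with $\tau(0)=0$. The derivative of $\tau$ vanishes nowhere, and $|\tau'(0)|=(\rho^\circ/\rho')(p)$.

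On this covering of $X^\circ$, with coordinate $t$, the points $y_i$ form a holomorphic motion. By S\l odkowski's theorem \cite{Sl} it extends to a holomorphic motion of the sphere. Pull back its Beltrami coefficients by a universal covering $\DD\to\Omega_p$ that sends $0$ to $u(p)$, and extend them by zero outside $\DD$. Let $w_t(\zeta)=\zeta+O(1/\zeta)$ be the normalized solutions of the resulting Beltrami equations, and put $D_t=w_t(\DD)$. This is the construction of the Bers fiber space \cite{Bers}. The map $w_t$ depends holomorphically on $t$, and $\{(t,\zeta):\zeta\in D_t\}$ is a holomorphic covering of the family of punctured spheres, universal on each fiber.

Since $w_t$ is univalent outside $\DD$, Koebe's theorem gives $|w_t|\leq2$ on $\bar\DD$. As $w_0$ is the identity, the Schwarz lemma gives $|w_t(\zeta)-\zeta|\leq3|t|$ there. Therefore
\begin{equation}\label{eq:discs}
\{|\zeta|<1-3|t|\}\subset D_t\subset\{|\zeta|\leq\min(2,1+3|t|)\}.
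\end{equation}
The map $u\circ\varpi$ lifts to a holomorphic function $\zeta(z)\in D_{\tau(z)}$ with $\zeta(0)=0$. For $V(z)$ we may take the logarithm of the hyperbolic density of $D_{\tau(z)}$ at $\zeta(z)$, so that $V(0)=\log2$. On $|z|=r$ we have $|\tau|\leq1/10$ and $|\zeta|\leq1/5$. By \eqref{eq:discs}, $J(p)$ is bounded above by an absolute constant $J_0$.

Suppose next that $|\tau|\leq\theta$ on the disc $|z|\leq1-\theta$, for a small $\theta>0$. Then $|\zeta(z)|\leq(1+3\theta)|z|/(1-\theta)$ on that disc, and \eqref{eq:discs} gives $J(p)\leq\kappa+O(\theta)$. This hypothesis holds as soon as $|\tau'(0)|$ is small enough in terms of $\theta$ alone. Indeed, consider a sequence of self-maps of $\DD$ that fix $0$, have no critical points, and have derivatives at $0$ tending to $0$. By Hurwitz's theorem, it tends to $0$ locally uniformly. Hence there is $\eta=\eta(\eps)>0$ such that
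\[
J(p)\leq(1+\eps)\kappa\quad\text{whenever}\quad(\rho^\circ/\rho')(p)\leq\eta .
\]

\smallskip\noindent\textbf{Step 3: conclusion.}
The set where $\rho^\circ/\rho'>\eta$ has $dA$-measure at most $2\pi a/\eta^2$. So \eqref{eq:Jint} gives
\[
\sum_vm_v-2\deg u\leq(1+\eps)(a+|R|)+\frac{J_0\,a}{\kappa\eta^2},
\]
which proves the lemma.
\end{proof}

\section{Proof of the Genus Lemma}\label{sec:genus}

\begin{genlem}
Let $K$ be a function field and let $\phi\in K(z)$ be normalized, non-isotrivial and not Latt\`es. Every low configuration $P\subset\PP^1(K)$ satisfies
\[
|P|\leq C(\chi(K)+3).
\]
\end{genlem}

By the Lefschetz principle we may assume that the constant field is $\CC$. By Lemma~\ref{lem:disc} we may assume that the critical points are rational. Let $g$ be the genus of $K$. Using Lemma~\ref{lem:crit}, fix a critical point $\omega$ with $\hh(\omega)\geq c\hp$. For a finite set $X\subset\PP^1(K)$, put
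\[
m(X)=\sum_v\max\{\delta_v(x,\omega):x\in X,\ \phi(x)\neq\phi(\omega)\},
\]
where an empty maximum is $0$. Two distinct points \emph{collide} at $v$ if $v$ is regular and their chordal valuation at $v$ is positive. By \eqref{eq:lip}, their images then either coincide or collide at $v$. Let $E(X)$ be the number of places at which two points of $X$ collide.

\begin{lemma}\label{lem:upper}
For every $\eps>0$ and every subset $X$ of a low configuration in $\PP^1(K)$,
\[
m(X)\leq\eps|X|\hp+C(d,\eps)\bigl(g+\hp+E(\phi(X))\bigr).
\]
\end{lemma}

\begin{proof}
Put $u=\phi(\omega)$, and let the $y_i$ be the points of $\phi(X)\setminus\{u\}$. If there are fewer than three of them, then $m(X)\leq C\hp$. Otherwise apply the Tangency Lemma, with $E$ consisting of the irregular places and the places where two of the $y_i$ collide.

Let $a_v$ be the term of $m(X)$ at $v$, which is a nonnegative integer. By \eqref{eq:double}, $\max_i\delta_v(u,y_i)$ is at least $2a_v-C\lambda_v$. For $v\in R$ it is at least $\max\{1,2a_v\}\geq1+a_v$. The left-hand side of the Tangency Lemma is therefore at least $|R|+m(X)-C\hp$. Since $|R|\leq C|X|\hp$, the result follows.
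\end{proof}

\begin{lemma}\label{lem:lower}
A low configuration $P\subset\PP^1(K)$ with $N\geq C$ points satisfies $m(P)\geq cN\hp$.
\end{lemma}

\begin{proof}
Put $L=\lfloor\frac12\log_dN\rfloor$ and $\Lambda=C\log N$. Let $P^\circ$ be the set of $x\in P$ such that $\phi(x)\neq\phi(\omega)$ and $\phi^i(x)\in P$ for all $i\leq L$. It has at least $N-L-d$ elements. For real $\mu>\Lambda\lambda_v$, let
\[
n=n(v,\mu)=|\{x\in P^\circ:\delta_v(x,\omega)\geq\mu\}|.
\]
We write $\int$ for the sum over $v$ of the integrals over $\mu>\Lambda\lambda_v$. By \eqref{eq:sum} and Lemma~\ref{lem:energy}, for large $N$ we have
\begin{equation}\label{eq:moments}
cN\hp\leq\int n\leq CN\hp,\qquad\int n(n-1)\leq CN(\log N)\hp .
\end{equation}
We shall remove the factor $\log N$ by following the orbit of $\omega$.

The points $\omega_i=\phi^i(\omega)$ are distinct. Let $Z=\bigcup_{i=0}^L\phi^{-1}(\omega_{i+1})$, and let $r_v$ be the largest value of $\delta_v$ on pairs of distinct points of $Z$. Put $\mu_v=r_v+(\Lambda+L+1)\lambda_v$. The points of $Z$ have height at most $Cd^L\hp$, so
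\[
\sum_v\mu_v\leq C\sqrt N(\log N)^2\hp .
\]
By \eqref{eq:moments} and the Cauchy--Schwarz inequality, the region $\mu\leq\mu_v$ contributes $o(N)\hp$ to $\int n$. Writing $\int'$ for the integral over $\mu>\mu_v$, we still have $\int'n\geq cN\hp$.

Suppose that $\mu>\mu_v$. For $0\leq i\leq L$, let $B_i$ be the disc $\delta_v(\cdot,\omega_i)\geq\mu-i\lambda_v$. These discs are disjoint, and $B_i\cap Z=\{\omega_i\}$. For $i<L$ we have $\phi(B_i)\subset B_{i+1}$. The degree of $\phi$ on $B_i$ is therefore its local degree at $\omega_i$. The product of these local degrees is at most $D=2^{2d-2}$. Hence each $B_i$ contains at least $n/D$ points of $P$.

It follows that at least $L(n/D)\max\{0,n/D-1\}$ ordered pairs of distinct points of $P$ satisfy $\delta_v\geq\mu-L\lambda_v$. Integrating and applying Lemma~\ref{lem:energy}, we get
\[
L\int'n\max\{0,n-D\}\leq CN(\log N)\hp .
\]
Thus $\int'n^2\leq CN\hp$. By the Cauchy--Schwarz inequality, the set where $n\geq1$ has measure at least $cN\hp$. This measure is at most $m(P)$.
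\end{proof}

\begin{proof}[Proof of the Genus Lemma]
Let $N=|P|$, which we may assume large. We must show that $N\hp\leq C(g+\hp)$.

Suppose first that $P$ is a chain, and let $X$ be its initial half. A collision in $\phi(X)$ produces, by iteration, at least $N/3$ collisions in $P$ at the same place. By \eqref{eq:coll}, $E(\phi(X))\leq C(\log N)\hp$. Lemmas~\ref{lem:upper} and~\ref{lem:lower}, applied to $X$, give the result.

Now let $P$ be invariant, and let $\Pi$ be its set of periodic points. Call a cycle \emph{long} if its length exceeds $\frac12\log_dN$. The other cycles contain at most $C\sqrt N$ points in all. A collision between a point of a long cycle $\alpha$ and a point of a cycle $\beta$ produces at least $|\alpha|$ such collisions at the same place. By \eqref{eq:coll},
\begin{equation}\label{eq:triples}
|\{(v,\alpha,\beta):\alpha\text{ is long and collides with }\beta\text{ at }v\}|\leq C|\Pi|\hp .
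\end{equation}
Applying \eqref{eq:coll} also to the union of the short cycles, we get $E(\Pi)\leq C(|\Pi|+N^{2/3})\hp$.

Let $Y\subset P$ be invariant. Under iteration, a colliding pair in $Y$ becomes either a colliding pair of periodic points or a colliding pair with a common image. There are at most $d(|Y|-|\phi(Y)|)$ pairs with a common image, and each collides at no more than $C\hp$ places. Therefore
\begin{equation}\label{eq:EY}
E(Y)\leq C\bigl(|\Pi|+N^{2/3}+|Y|-|\phi(Y)|\bigr)\hp .
\end{equation}

Fix a small $\theta>0$. For $N$ large in terms of $\theta$, we shall find an invariant set $P'\subset P$ and a random subset $X\subset P'$, containing each point with the same probability $\eta$, such that
\begin{equation}\label{eq:goal}
\eta|P'|\geq c(d,\theta)N,\qquad\Ex\,E(\phi(X))\leq C\theta\eta|P'|\hp .
\end{equation}
This suffices. Indeed, $\Ex\,m(X)\geq\eta\,m(P')\geq c\eta|P'|\hp$ by Lemma~\ref{lem:lower}. Taking expectations in Lemma~\ref{lem:upper}, with $\eps=c/2$, gives
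\[
\eta|P'|\hp\leq C(g+\hp)+C\theta\eta|P'|\hp ,
\]
and we choose $\theta$ so that $C\theta\leq1/2$.

Put $N_j=|\phi^j(P)|$, and choose $J=J(\theta)\geq1$ with $(1-\theta)^J\leq\theta^2/J$.

\smallskip\noindent\textbf{Case 1: $|\Pi|\geq\theta^3N/J$.}
Let $P'$ be the union of the long cycles, so that $|P'|\geq|\Pi|/2$. Select each long cycle independently with probability $\eta=\theta$. By \eqref{eq:triples}, collisions between different cycles contribute at most $C\theta^2|P'|\hp$ to the expectation. By \eqref{eq:coll}, a single cycle $\alpha$ has $E(\alpha)\leq C(\log2|\alpha|)\hp$, since each collision is repeated $|\alpha|$ times. For a long cycle this is at most $\theta|\alpha|\hp$. So \eqref{eq:goal} holds.

\smallskip\noindent\textbf{Case 2: $N_J\leq\theta^2N/J$.}
Let $P'=P$, and select each point independently with probability $\eta=\theta/J$. A collision between points with different images under $\phi^J$ gives a collision in $\phi^J(P)$. Since $|\Pi|\leq N_J$, \eqref{eq:EY} shows that this happens at no more than $C\theta\eta N\hp$ places.

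Each fiber of $\phi^J$ has at most $d^J$ points. Applying \eqref{eq:coll} to its intersection with $P$, we find at most $CJN\hp$ triples $(v,y,y')$ such that $y,y'\in P$ lie in one fiber and collide at $v$. Both points belong to $\phi(X)$ with probability at most $d^2\eta^2$. These collisions contribute at most $C\eta^2JN\hp=C\theta\eta N\hp$, and \eqref{eq:goal} holds.

\smallskip\noindent\textbf{Case 3: neither of the above.}
Then $N_J>(1-\theta)^JN$, so $N_{j+1}\geq(1-\theta)N_j$ for some $j<J$. Take $X=P'=\phi^j(P)$ and $\eta=1$. We have $|P'|\geq\theta^2N/J$, and hence $|\Pi|\leq\theta|P'|$. Now \eqref{eq:goal} follows from \eqref{eq:EY}.
\end{proof}

\section{Orbit varieties}\label{sec:orbit}

In this section and the next, $k$ is any algebraically closed field of characteristic zero. Let $\phi$ be a normalized map over an extension of $k$, and let $A$ be a nonempty configuration. A chain that meets $\{0,1,\infty\}$ becomes invariant when these three points are added. So from now on we assume that chains avoid them.

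Introduce a variable $z_a$ for each $a\in A\setminus\{0,1,\infty\}$, and let $z_0=0$, $z_1=1$. For each variable other than the top of a chain, we impose the \emph{orbit equation}
\[
z_{\phi(a)}\,q(z_a)=z_a(z_a-1)p(z_a),
\]
to be read as $q(z_a)=0$ if $\phi(a)=\infty$. Here the coefficients $b$ of $p$ and $q$ are also variables. Let $V_A$ be the set of solutions with $b\in\mathcal B$. The map $\phi$ and the points of $A$ give a point $\mathbf z_A$ of $V_A$.

The vector $b$, together with the top if there is one, determines a point of $V_A$ up to finitely many choices. So $\dim V_A\leq2d-1$. The generic point of an irreducible subvariety through $\mathbf z_A$ gives a map with a configuration of the same shape, again consisting of distinct points. If $\phi$ is not Latt\`es, then neither is this map.

\begin{lemma}\label{lem:bezout}
Let $Y$ be an irreducible component of the subset of $V_A$ defined by a set $\RR$ of multilinear polynomials in the $z_a$. Then $\deg Y\leq e^{C|A|}$. Moreover, $Y$ is a component of a subset of $V_A$ defined by at most $2d-1$ polynomials. Each of these is a linear combination of members of $\RR$, with integer coefficients whose absolute values have sum at most $e^{C|A|}$.
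\end{lemma}

\begin{proof}
The orbit equations have degree at most $d+1$, and the members of $\RR$ have degree at most $|A|$. Suppose that $j\leq2d-1$ combinations have been chosen. By B\'ezout's inequality, the degrees of the components of the resulting set have sum at most $(d+1)^{|A|}|A|^j\leq e^{C|A|}$.

For each component that strictly contains $Y$, choose a member of $\RR$ that does not vanish on it. Some combination of these, with nonnegative integer coefficients bounded by the number of components, vanishes on none of them. Imposing it lowers the largest dimension of a component that strictly contains $Y$. After at most $2d-1$ steps no such component remains.
\end{proof}

We also need to bound the genus of a curve that occurs as a component, possibly with high multiplicity. The following lemma is a weak form of Kawamata's subadjunction \cite{Ka}; compare \cite{dFE}.

\begin{lemma}\label{lem:adj}
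Let the curve $\Gamma\subset\Aff^n$, $n\geq2$, be an irreducible component of the set of common zeros of polynomials $F_1,\dots,F_m,G_1,\dots,G_l$. Suppose that $dF_1,\dots,dF_m$ are independent at the generic point of $\Gamma$. Suppose also that the product $F_1\cdots F_m$, and each $G_j$, has degree at most $a_i$ in the $i$-th coordinate $z_i$. Then the geometric genus $g$ of $\Gamma$ satisfies
\[
2g-2\leq(n-m)^2\sum_ia_i\deg(z_i|_\Gamma).
\]
\end{lemma}

\begin{proof}
Put $r=n-m$ and $W=(\PP^1)^n$. Let $H_1,\dots,H_n$ be the coordinate divisor classes, and let $L=\sum a_iH_i$. Let $D$ be the closure in $W$ of the divisor of $F_1\cdots F_m$. Let $\mathfrak a$ be the base ideal of all the $F_i$ and $G_j$, viewed as sections of $L$. Put $\eps=1/(m+1)$.

At the generic point of $\Gamma$, the divisor $D$ has simple normal crossings and $\mathfrak a$ is primary to the maximal ideal. Let $\kappa$ be the log canonical threshold of $\mathfrak a$ at that point, relative to the pair $(W,(1-\eps)D)$. Blowing up $\Gamma$ shows that
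\[
\kappa\leq n-1-(1-\eps)m\leq r.
\]
Since $\kappa$ is the threshold, the multiplier ideal $\mathcal J=\mathcal J((1-\eps)D;\mathfrak a^\kappa)$ agrees with the ideal of $\Gamma$ at the generic point.

For every $I\subset\{1,\dots,n\}$, the class
\[
(r+1)L-\sum_{i\in I}H_i-K_W-(1-\eps)D-\kappa L
\]
is ample, because $K_W=-2\sum H_i$. By Nadel's vanishing theorem \cite[\S9.4]{La}, the sheaf $\mathcal J((r+1)L-\sum_{i\in I}H_i)$ has no higher cohomology. Every point of $W$ is cut out by sections of $H_1,\dots,H_n$. Tensoring their Koszul complex with $\mathcal J((r+1)L)$ gives a complex that is exact away from this point. By \cite[Appendix B.1]{La}, it follows that $\mathcal J((r+1)L)$ is globally generated.

We can therefore find sections $F_{m+1},\dots,F_{n-1}$ of $(r+1)L$, vanishing on $\Gamma$, such that $dF_1\wedge\dots\wedge dF_{n-1}$ is nonzero at the generic point of $\Gamma$. Along the closure of $\Gamma$, this form is a vector field tangent to $\Gamma$, with values in $K_W+D+(r^2-1)L$. In characteristic zero, derivations extend to the normalization \cite{Se}. Hence
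\[
2g-2\leq(K_W+D+(r^2-1)L)\cdot\Gamma\leq r^2L\cdot\Gamma .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:comp}
Let the curve $\Gamma$ be a component of a subset of $\Aff^1\times V_A$ defined by polynomials of degree at most $\ell$ in the coordinate $t$ of $\Aff^1$, and of degree at most one in each other coordinate. Suppose that $b$ is nonconstant on $\Gamma$, and that the generic point of $\Gamma$ gives a low configuration of $|A|$ distinct points. Then, with heights computed on $\Gamma$,
\[
\chi(k(\Gamma))\leq C\bigl(|A|+\ell\,h(t)/\hp\bigr).
\]
For curves in $V_A$ itself, the same holds without the last term.
\end{lemma}

\begin{proof}
At the generic point of $\Gamma$, and modulo the differentials $db_j$, the differential of the orbit equation of $a$ is a nonzero multiple of $dz_{\phi(a)}-\phi'(z_a)\,dz_a$. (If $\phi(a)=\infty$, it is $q'(z_a)\,dz_a$.) Set aside the equations of the critical points, and one equation from each cycle of multiplier $1$. By Fatou's theorem there are at most $2d-2$ such cycles, so at most $4d$ equations are set aside.

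The remaining equations have independent differentials. Indeed, in a linear relation among them, the coefficients at nonperiodic points vanish, by induction starting from the points with no preimage in $A$. Around a cycle, each coefficient is $\phi'(z_a)$ times the coefficient at the next point $a$. So these coefficients vanish too, either because one of the equations is absent or because the multiplier is not $1$.

Take the remaining equations as the $F_i$ in Lemma~\ref{lem:adj}, and all the other equations as the $G_j$. Then $n-m\leq C$. We may take $a_i=|A|$ for the coordinates of $b$, $a_i=2d$ for the $z_a$, and $a_i=\ell$ for $t$. Since every $z_a$ has degree at most $C\hp$ on $\Gamma$, the lemma follows.
\end{proof}

\section{Proof of the Isolation Lemma}\label{sec:iso}

Let $P$ be a configuration, and let $\RR$ be a set of multilinear polynomials over $k$ in the variables $z_a$ that vanish at $\mathbf z_P$. We say that $\RR$ is \emph{$M$-dense} if, for any $M$ of the variables, it contains a nonzero polynomial involving only those variables. For a configuration $A\subset P$, let $Z_A\subset V_A$ be the set defined by the members of $\RR$ that involve only variables of $A$.

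\begin{isolem}
Let $\phi\in k(z)$ be normalized and not Latt\`es. Let $P\subset\PP^1(k)$ be a configuration with an $M$-dense set of relations. If $|P|\geq CM$, then there is a configuration $A\subset P$, with $|A|\leq CM$, such that $\mathbf z_A$ is an isolated point of $Z_A$. If $P$ is a chain, then $A$ is a chain with the same top.
\end{isolem}

In the next lemma, $\phi$ and $P$ may be defined over an extension of $k$.

\begin{lemma}\label{lem:descent}
For every $B\geq2$ there is a constant $C_B$, depending only on $B$ and $d$, with the following property. Suppose that $\RR$ is $M$-dense and $|P|\geq C_BM$. Then there are configurations $A\subset A'\subset P$ with
\[
B(|A|+M)\leq|A'|\leq C_BM,
\]
a component $Y$ of $Z_A$ of largest dimension among those through $\mathbf z_A$, and an irreducible variety $Y'\subset V_{A'}$ through $\mathbf z_{A'}$ that dominates $Y$, such that
\[
[k(Y'):k(Y)]\leq e^{CM}.
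\]
Here $C$ does not depend on $B$. The sets $A$ and $A'$ are either both invariant or chains with a common top. This top is that of $P$ if $P$ is a chain, and is periodic otherwise.
\end{lemma}

\begin{proof}
Choose nonempty configurations $A_0\subset\dots\subset A_{2d}\subset P$, of size at most $C_BM$, with $|A_{i+1}|\geq B(|A_i|+M)$. If $P$ is a chain, or contains a sufficiently long cycle, use chains with a common top. Otherwise all cycles have length $O_B(M)$. We then build invariant sets by adding first one cycle at a time, and afterwards one point at a time.

Let $n_i$ be the largest dimension of a component of $Z_{A_i}$ through $\mathbf z_{A_i}$. The projections $Z_{A_{i+1}}\to Z_{A_i}$ have finite fibers, so $2d-1\geq n_0\geq\dots\geq n_{2d}\geq0$. Choose $i$ with $n_i=n_{i+1}$, and put $A=A_i$ and $A'=A_{i+1}$. Let $Y'$ be a component of $Z_{A'}$ of this dimension through $\mathbf z_{A'}$. The closure $Y$ of its image is a component of $Z_A$ of the required kind.

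Let $D=[k(Y'):k(Y)]$. We shall find at least $c\log D$ variables whose multilinear monomials are linearly independent over $k(Y)$. The relations of $Z_{A'}$ vanish on $Y'$, so this forces $c\log D<M$.

Build $k(Y')$ from $k(Y)$ in steps. At each step, adjoin either a point whose image is already in the field, or a periodic point together with its cycle. Consider a step that adjoins $x$ and has degree $D'\geq2$. In the first case $D'\leq d$, and we select $x$. In the second case, take the largest $j$ with $1+d+\dots+d^{j-1}<D'$, and select $x,\phi(x),\dots,\phi^{j-1}(x)$, where $\phi$ now denotes the generic map on $Y$.

A multilinear relation among these points over the previous field gives a polynomial equation for $x$ of degree less than $D'$. It therefore holds identically when $x$ is replaced by an indeterminate $z$. But $z$ has degree $d\geq2$ over the field generated by $\phi(z)$. By induction on $j$, the relation is trivial. In particular, the selected points are distinct.

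Thus each step supplies at least $c\log D'$ variables whose multilinear monomials are independent over the previous field. The products of these monomials over all the steps are independent over $k(Y)$.
\end{proof}

We shall cut varieties down to curves as follows. Suppose that $\dim Y\geq1$. Choose a transcendence basis of $k(Y)$ among the coordinates. Let $k'$ be the algebraic closure of the field generated over $k$ by all its members but one. Then $k'k(Y)$ is the function field of a curve $\Gamma$ over $k'$, which we call a \emph{slice} of $Y$. We have $\deg\Gamma\leq\deg Y$. The slice is a component of the subset of $Z_A$, over $k'$, obtained by setting some coordinates equal to constants. In the situation of Lemma~\ref{lem:descent}, the generic configuration on $Y'$ becomes rational over an extension $K'$ of $k'(\Gamma)$ of degree at most $e^{CM}$.

\begin{proposition}\label{prop:degree}
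Let $K$ be a function field over $k$, and let $\phi\in K(z)$ be normalized and not Latt\`es. Let $P\subset\PP^1(K)$ be a configuration. Suppose that the coordinates of $\mathbf z_P$ have degree at most $\Delta$ and are not all constant. Then $|P|\leq C\log2\Delta$.
\end{proposition}

\begin{proof}
If $b$ is constant, then $P$ is a chain of nonconstant points. Their degrees are multiplied by $d$ at each step, and the result is clear. So assume that $b$ is nonconstant. If $P$ is a chain, we can make it low by discarding at most $C\log2\Delta$ points from the top.

The $2^M$ multilinear monomials in $M$ of the points lie in a Riemann--Roch space of dimension at most $M\Delta+1$. Hence the set of all multilinear relations over $k$ is $M$-dense for some $M\leq C\log2\Delta$. Suppose that $|P|\geq C_BM$, and apply Lemma~\ref{lem:descent}. Note that $b$ is nonconstant on $Y$.

There is a slice $\Gamma$ of $Y$ on which $b$ is nonconstant and the configuration is low. If $\dim Y=1$, then $\mathbf z_A$ is a generic point of $Y$, and we take $\Gamma=Y$. If $\dim Y\geq2$, we choose the transcendence basis among the coordinates of $b$ and the top, including the top if there is one and it is nonconstant. We leave a coordinate of $b$ free. The top is then constant on $\Gamma$.

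Lemma~\ref{lem:comp} gives $\chi(k'(\Gamma))\leq C|A|$. Lemma~\ref{lem:disc} then gives $\chi(K')\leq C(|A|+M)$. By the Genus Lemma, $|A'|\leq C(|A|+M)$, with $C$ independent of $B$. This is a contradiction when $B>C$.
\end{proof}

\begin{proof}[Proof of the Isolation Lemma]
Apply Lemma~\ref{lem:descent} with $B$ large. It suffices to show that $Y$ is a point. If it is not, take any slice $\Gamma$. By Lemma~\ref{lem:bezout}, $\deg\Gamma\leq e^{C|A|}$. Over $K'$, the coordinates of $b$, and the top if there is one, therefore have degree at most $e^{C(|A|+M)}$.

The same kind of bound holds for all the points of the generic configuration on $Y'$. Indeed, their canonical heights are either zero or at most that of the top. Proposition~\ref{prop:degree} now gives $|A'|\leq C(|A|+M)$, a contradiction when $B>C$.
\end{proof}

\section{Proof of the Relation Lemma}\label{sec:rel}

\begin{rellem}
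Let $K$, $S$ and $s$ be as in Theorem~\ref{thm:nf}. Let $\phi\in K(z)$ be normalized and not Latt\`es, with potentially good reduction outside $S$ and with $\hp\geq C$. There is an exceptional set of at most $C$ points such that any $M\geq C\log2s$ finite points of $\PrePer(\phi,K)$ outside it satisfy a nonzero multilinear relation with coefficients in $\{0,\pm1\}$.
\end{rellem}

After an extension of bounded degree, we may assume that the critical points $\omega_1,\dots,\omega_{2d-2}$, listed with multiplicity, are rational. We first show that, at the places of $S$, most preperiodic points are very well approximated by a set of bounded size. For $j\geq1$, put
\[
w_v(x)=\min\Bigl\{j\lambda_v,\ \max_{\beta\in\phi^{-j}(\{0,\infty\})}\delta_v(x,\beta)\Bigr\}.
\]

\begin{lemma}\label{lem:approx}
For every $B>0$ there are $j$ and $C_B$, depending only on $B$ and $d$, such that if $\hp\geq C_B$, then all but at most $C_B$ points $x\in\PrePer(\phi,K)$ satisfy
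\[
\sum_{v\in S}w_v(x)\geq B\hp .
\]
\end{lemma}

\begin{proof}
For noncritical $x$, put
\[
\ell_v(x)=\lim_{y\to x}\bigl(\GG_v(x,y)-\GG_v(\phi(x),\phi(y))\bigr).
\]
This is the logarithm of the chordal derivative of $\phi$ at $x$, plus $2\psi_v(x)-2\psi_v(\phi(x))$. For $v\notin S$ we have $\ell_v\leq0$, as one sees in a coordinate of good reduction. Factoring the Jacobian of $F$ into linear forms, as in DeMarco's formula \cite{De}, gives
\[
\ell_v(x)=L_v-\sum_i\GG_v(x,\omega_i)
\]
for a constant $L_v$. Evaluating at a point far from all the $\omega_i$ shows that $L_v\leq C\lambda_v$. At a noncritical preperiodic point, the product formula gives $\sum_v\ell_v=0$. So, by \eqref{eq:sum} and Lemma~\ref{lem:crit},
\[
\sum_vL_v=\sum_i\hh(\omega_i)\geq c_1\hp
\]
for some $c_1=c_1(d)>0$, provided that $\hp\geq C$.

We choose $j$ large, then $\Lambda$ large in terms of $j$, and then $C_B$. Put $\eps=c_1/4d$. If $N$ preperiodic points $x$ satisfy $\sum_v\GG_v^\Lambda(x,\omega_i)>\eps\hp$, then Lemma~\ref{lem:energy} gives
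\[
\eps^2\leq C\bigl(\Lambda^2/N+\Lambda e^{-c\Lambda}+\Lambda/\hp\bigr).
\]
Hence $N\leq C\Lambda^2$. Exclude those $x$ for which one of $x,\dots,\phi^{j-1}(x)$ is critical or satisfies that inequality for some $i$. For any other $x$, put
\[
T_v=\sum_{n<j}\Bigl(L_v-\sum_i\GG_v^\Lambda(\phi^n(x),\omega_i)\Bigr).
\]
Then $\sum_vT_v\geq c_1j\hp/2$ and $T_v\leq Cj\lambda_v$.

Let $S'$ be the set of places at which $\delta_v(\phi^n(x),\omega_i)>\Lambda\lambda_v$ for some $n<j$ and some $i$. All these points have height at most $C\hp$, so $\sum_{v\in S'}\lambda_v\leq Cj\hp/\Lambda$. Thus $\sum_{v\in S'}T_v\leq\hp$ once $\Lambda\geq Cj^2$. For $v\notin S'$ we have $T_v=\sum_{n<j}\ell_v(\phi^n(x))$, which is at most $0$ when $v\notin S$. Therefore
\begin{equation}\label{eq:Tv}
\sum_{v\in S\setminus S'}T_v\geq(c_1j/2-1)\hp .
\end{equation}

For $v\notin S'$, the logarithm of the chordal derivative of $f=\phi^j$ at $x$ lies between $T_v-4\lambda_v$ and $j\lambda_v$. Use the coordinate $z$ or $1/z$ in the source, so that $|x|_v\leq1$. The chordal derivative is then at most $|f'(x)/f(x)|_v$. Expanding $f'/f$ in partial fractions, we obtain
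\[
w_v(x)\geq T_v-4\lambda_v-\iota_v\log(2d^j).
\]
(If $f(x)$ is $0$ or $\infty$, then $w_v(x)=j\lambda_v$ and this is immediate.) Since $w_v\geq0$ at every place, \eqref{eq:Tv} gives $\sum_{v\in S}w_v(x)\geq(c_1j/4-C)\hp$ for large $\hp$. Here $C$ does not depend on $j$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of the Relation Lemma]
Apply Lemma~\ref{lem:approx} with $B=B(d)$ large, and let $x_1,\dots,x_M$ be nonexceptional points. Put $W_v=\sum_iw_v(x_i)$, and let $S_1$ be the set of $v\in S$ with $W_v>M\lambda_v$. Then
\begin{equation}\label{eq:W}
\sum_{v\in S_1}W_v\geq(B-C)M\hp .
\end{equation}
For $v\in S_1$, call a set $I\subset\{1,\dots,M\}$ \emph{light} if $\sum_{i\in I}w_v(x_i)\leq W_v/4$. Since $0\leq w_v\leq j\lambda_v$, Hoeffding's inequality shows that there are at most $2^Me^{-M/8j}$ light sets.

Let $\beta_{v,i}$ be a point of $\phi^{-j}(\{0,\infty\})$ nearest to $x_i$ at $v$. Represent it by a vector $(t,1)$ or $(1,t)$ with $|t|_v\leq1$, and let $\beta'_{v,i}$ be $(1,0)$ or $(0,1)$ respectively. Regard a multilinear polynomial $Q$ as a multilinear form in $M$ vectors. For each $v\in S_1$ and each light set $I$, we require that $Q$ vanish on the tuple whose $i$-th entry is $\beta'_{v,i}$ for $i\in I$ and $\beta_{v,i}$ for $i\notin I$.

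This value of $Q$ is a polynomial of degree at most $M$ in at most $2d^j$ numbers $t$. We treat these numbers as indeterminates and make the polynomial vanish identically. In all, this imposes
\[
n\leq s\,2^Me^{-M/8j}(M+1)^{2d^j}
\]
linear equations, with coefficients $0$ and $1$, on the $2^M$ coefficients of $Q$. For $M\geq C\log2s$ we have $(2^M+1)^n<2^{2^M}$. By the pigeonhole principle, there is a nonzero solution $Q$ with coefficients in $\{0,\pm1\}$.

At $v\in S_1$, expand a vector of norm one representing $x_i$ in the basis $\beta_{v,i},\beta'_{v,i}$. The first coefficient has absolute value at most $1$, and the second at most $2^{\iota_v}e^{-w_v(x_i)}$. Only sets $I$ that are not light contribute to the value of $Q$. Hence
\[
\log\frac{|Q(x_1,\dots,x_M)|_v}{\prod_i\|x_i\|_v}\leq-\frac{W_v}4+CM\iota_v .
\]
At the other places, the left-hand side is at most $CM\iota_v$. If the value of $Q$ were nonzero, the product formula would give
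\[
\frac14\sum_{v\in S_1}W_v\leq\sum_ih(x_i)+CM\leq CM\hp ,
\]
with $C$ independent of $B$. For large $B$ this contradicts \eqref{eq:W}.
\end{proof}

\section{Proofs of the theorems and their corollaries}

We use the arithmetic B\'ezout inequality of Krick, Pardo and Sombra \cite[\S2]{KPS} in the following form. Let $m$ polynomials in $n$ variables have integer coefficients of absolute value at most $e^H$, and degrees at most $d_1,\dots,d_m$, where $d_i\geq1$. Then every isolated common zero has height at most
\[
d_1\cdots d_m\bigl(mH+2n\log(n+1)\bigr).
\]

\begin{proof}[Proof of Theorem~\ref{thm:nf}]
Normalize $\phi$ over an extension of bounded degree. This multiplies $s$ by at most $C$. The set $P=\PrePer(\phi,K)$ is finite and invariant. Take $k=\bar\QQ$, and let $\RR$ be the set of multilinear relations with coefficients in $\{0,\pm1\}$. By the Relation Lemma, $\RR$ is $M$-dense for some $M\leq C\log2s$.

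Suppose that $|P|\geq CM$. The Isolation Lemma gives a configuration $A$, with $|A|\leq C\log2s$, such that $\mathbf z_A$ is isolated in $Z_A$. By Lemma~\ref{lem:bezout}, it is an isolated zero of the orbit equations together with at most $2d-1$ multilinear polynomials, whose coefficients are integers of size at most $e^{C|A|}$. The product of the degrees of all these equations is at most $e^{C|A|}$. Since $b$ is among the coordinates of $\mathbf z_A$, the arithmetic B\'ezout inequality gives
\[
\hmin(\phi)\leq\hp\leq e^{C|A|}\leq(2s)^C .
\]
This contradicts the hypothesis if the constant in the theorem is large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The exceptions give points of $\mathrm M_d(\bar\QQ)$ of bounded height and of degree at most $2s$. By Northcott's theorem there are finitely many such points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
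Normalize $\phi$ over an extension of bounded degree. This multiplies the gonality by at most $C$. We claim that every low configuration $P\subset\PP^1(K)$ has at most $C\log2\gamma$ points.

Choose $t\in K$ of degree $\gamma$. Since $b$ is nonconstant, $\gamma\leq\hp$. Put $\ell=\lceil\hp/\gamma\rceil\leq2\hp/\gamma$. Let $\RR$ be the set of multilinear relations whose coefficients are polynomials in $k[t]$ of degree at most $\ell$. The products of $1,t,\dots,t^\ell$ with the multilinear monomials in $M$ points number at least $2^M\hp/\gamma$. They lie in a Riemann--Roch space of dimension at most $CM\hp$. So $\RR$ is $M$-dense for some $M\leq C\log2\gamma$.

We may assume that $|P|\geq CM$, and apply the Isolation Lemma over the algebraic closure of $k(t)$. It gives $A\subset P$ with $|A|\leq CM$ and $\mathbf z_A$ isolated. Let $\Gamma$ be the curve over $k$ with generic point $(t,\mathbf z_A)$. It is a component of the subset of $\Aff^1\times V_A$ defined by the relations on $A$. On $\Gamma$, as on $K$, we have $\ell\,h(t)/\hp\leq2$. Lemma~\ref{lem:comp} therefore gives
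\[
\chi(k(\Gamma))\leq C\log2\gamma .
\]
The field $K'=k(\Gamma)(P)$ lies between $k(t)$ and $K$, so $[K':k(\Gamma)]\leq\gamma$. By Lemma~\ref{lem:disc}, $\chi(K')\leq C\log2\gamma$. The Genus Lemma, applied over $K'$, proves the claim.

Every finite set of rational preperiodic points lies in a finite invariant subset of $\PP^1(K)$, so the first assertion follows. If $x$ is not preperiodic, the iterates $\phi^n(x)$ with $d^n\hh(x)\leq\hp$ form a low chain. Hence $d^n\hh(x)>\hp$ for some $n\leq C\log2\gamma$, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ubc}]
Combine Theorem~\ref{thm:ff} with Proposition~\ref{prop:lattes} below.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
Over the function field of such a curve, the map has at least $n$ rational preperiodic points. Apply Theorem~\ref{thm:ff}.
\end{proof}

\section{Latt\`es maps}\label{sec:lattes}

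For completeness we include the remaining case of Corollary~\ref{cor:ubc}. It is a standard consequence of Abramovich's theorem \cite{Ab} that the gonality of the modular curve $X_1(n)$ is at least a constant times $n^2$.

\begin{proposition}\label{prop:lattes}
A non-isotrivial Latt\`es map over a function field $K$ of gonality $\gamma$ has $O(\gamma^{3/2})$ rational preperiodic points.
\end{proposition}

\begin{proof}
Such a map has four postcritical points \cite{Mi}, which become rational over an extension of degree at most $24$. The double cover branched at these points is a non-isotrivial elliptic curve, with one of the ramification points as origin. The preperiodic points are the images of its torsion points. A $K$-rational preperiodic point thus gives a torsion point, of some order $n$, over a field of gonality at most $48\gamma$. The corresponding curve dominates $X_1(n)$, so $n=O(\sqrt\gamma)$. There are $O(\gamma^{3/2})$ torsion points of such orders.
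\end{proof}

Neither theorem extends to Latt\`es maps. Consider the map induced by doubling on an elliptic curve. A torsion point of order $n$ gives at least $n/2$ preperiodic points over an extension of degree at most $n^2$. For a non-isotrivial curve over $k(t)$, this extension has $\gamma\leq n^2$. For a curve over $\QQ$ whose $j$-invariant is an arbitrarily large integer, we may take $s\leq n^2$.

\end{document}
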